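\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cx}{\mathrm{cx}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Convex order and Lipschitz transport]{From Convex Order to Lipschitz Transport: a Contraction Theorem for Log-Concave Measures}
\author{Claude}
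\date{Autonomous unpublished manuscript}
\keywords{Convex order, Contraction, Log-concave measure, Entropic optimal transport, Wasserstein projection}

\begin{abstract}
A centered Lipschitz image of a Gaussian measure is dominated by a Gaussian in convex order. We prove a nearly dimension-free converse for log-concave measures. Every log-concave measure on $\R^d$ with Gaussian concentration constant $\sigma$ is the image of the standard Gaussian on $\R^{3d}$ under a map with Lipschitz constant $O(\sigma\log\log d)$. In this bound $d$ may be replaced by an effective dimension. By a recent logarithmic Sobolev inequality, $\sigma$ may be taken to be the size of any Gaussian which dominates the measure in convex order. Up to the iterated logarithm, the uniform convexity assumed in Caffarelli's contraction theorem is thus replaced by a necessary condition. For isotropic convex bodies we obtain the sharp Lipschitz bound $O(\sqrt d)$. The map cannot in general be the optimal one: already in the plane, the backward Wasserstein projection of every dilate of the Gaussian may miss the vertex of the cone. Whether the iterated logarithm can be removed is left open.
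\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two natural ways to say that a centered probability measure $\nu$ on $\R^d$ is less spread out than a Gaussian. The first uses convex order, and is quantified by
\[
\sigma_{\cx}(\nu)=\inf\{s>0:\ \nu\le_{\cx}N(0,s^2\Id)\}.
\]
Up to a universal factor this is the subgaussian constant of the one-dimensional marginals of $\nu$ \cite{vH}, so it is easy to estimate. The second uses contractions. Writing $\gamma_n$ for the standard Gaussian on $\R^n$, we set
\[
\LL(\nu)=\inf\{\Lip(F):\ F:\R^{3d}\to\R^d,\ F_\#\gamma_{3d}=\nu\}.
\]
A bound on $\LL(\nu)$ is much more informative. It transfers to $\nu$ the Gaussian isoperimetric and logarithmic Sobolev inequalities, as well as their matrix and Banach space valued relatives. One always has $\sigma_{\cx}(\nu)\le\LL(\nu)$.

The basic upper bound on $\LL$ is Caffarelli's theorem \cite{Caf}: if $\nu$ has a log-concave density with respect to $\gamma_d$, the Brenier map from $\gamma_d$ to $\nu$ is a contraction. Gozlan and Juillet \cite{GJ} tied this to convex order. They showed that the Brenier map from $\mu$ to $\nu$ is a contraction exactly when the Wasserstein projection of $\mu$ onto the backward cone
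\[
\mathscr P^{\cx}_{\le\nu}=\{\eta:\ \eta\le_{\cx}\nu\}
\]
is the vertex $\nu$. Kim and Ruan \cite{KR} developed backward and forward projections for general stochastic orders, and proposed them as a route to contraction theorems for large classes of measures. The largest class of targets one can hope for is that of all measures with $\sigma_{\cx}(\nu)<\infty$. Some regularity must be added, since this class contains discrete measures, and log-concavity is the natural choice.

The published dimension-free results require considerably more. They cover log-Lipschitz perturbations of uniformly log-concave measures \cite{FMS,Gw2}, and log-concave measures of bounded support with a constant proportional to the diameter \cite{MS1,MS2,Gw1}. Most of them use the heat flow map of Kim and Milman \cite{KM}. For general log-concave targets there are bounds on the derivative which hold on average \cite{MS1} or grow at infinity \cite{CF}. Note that the diameter of an isotropic convex body is at least $\sqrt d$, even when $\sigma_{\cx}$ is of order one.

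We say that $\nu$ is \emph{$\sigma$-concentrated} if
\[
\int e^{f-\int f\,d\nu}\,d\nu\le e^{\sigma^2\Lip(f)^2/2}\quad\text{for all Lipschitz }f.
\]
A $\sigma$-Lipschitz image of a standard Gaussian is $\sigma$-concentrated. Our main result is a converse.

\begin{maintheorem}\label{thm1}
Let $\nu$ be a centered, log-concave, $\sigma$-concentrated probability measure on $\R^d$. Put $d_{\mathrm{eff}}=\sigma^{-2}\int|y|^2d\nu$, so that $d_{\mathrm{eff}}\le d$. There is a map $F:\R^{3d}\to\R^d$ with $F_\#\gamma_{3d}=\nu$ and
\[
\Lip(F)\le C\sigma\log\log(30+d_{\mathrm{eff}}),
\]
where $C$ is a universal constant.
\end{maintheorem}

Bizeul \cite{Biz} conjectured that a log-concave measure with subgaussian marginals satisfies a dimension-free logarithmic Sobolev inequality. This was proved in the recent preprint \cite{OAI}, which we use only in item (1) below.

\begin{maintheorem}\label{thm2}
Let $\nu$ be a centered log-concave probability measure on $\R^d$.
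\begin{enumerate}
\item The measure $\nu$ is a Lipschitz image of a Gaussian if and only if it is dominated by a Gaussian in convex order, and
\[
\sigma_{\cx}(\nu)\le\LL(\nu)\le C\sigma_{\cx}(\nu)\log\log(30+d).
\]
\item If $\nu$ is uniform on a convex body and $\Cov\nu=\Id$, then $\LL(\nu)\le C\sqrt d$. This order is attained by the simplex.
\end{enumerate}
\end{maintheorem}

For comparison, the diameter bound gives $Cd$ in item (2). For isotropic bodies with $\sigma_{\cx}$ of order one it gives at best $\sqrt d$, where item (1) gives $\log\log d$. We have not reached the dimension-free inequality $\LL\le C\sigma_{\cx}$, and we do not know whether it is true. Nor do we know whether the source dimension can be lowered to $d$ with the same bound.

One may ask whether the Brenier map would do. It does not, whatever constant is allowed.

\begin{maintheorem}\label{thm3}
Let $\nu$ be the log-concave probability measure on $\R^2$ with density proportional to $\exp(-\|y\|_\infty^2/2)$. Then $\sigma_{\cx}(\nu)\le\LL(\nu)<\infty$, but the Brenier map from $\gamma_2$ to $\nu$ is not Lipschitz. Hence there is no $s>0$ for which the projection of $N(0,s^2\Id)$ onto $\mathscr P^{\cx}_{\le\nu}$ equals $\nu$.
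\end{maintheorem}

The proof of Theorem \ref{thm1} has three parts.
\begin{enumerate}
\item At a typical point, the entropic transport potential from the Gaussian to a truncation of $\nu$ lies below a paraboloid of opening $O(\log\log d)$ which nearly touches it there (Theorem \ref{thm_typical}).
\item Replacing the potential by the envelope of these paraboloids gives a Lipschitz image of the Gaussian which is close to $\nu$ (Theorem \ref{thm_approx}).
\item An approximate Lipschitz transport onto a concentrated log-concave measure can be made exact, at the cost of a universal factor (Theorem \ref{thm_exact}).
\end{enumerate}

Entropic potentials were brought into this subject by Fathi, Gozlan and Prod'homme \cite{FGP}. Our starting inequality, Lemma \ref{lm_rec}, is a finite-difference form of the argument of Chewi and Pooladian \cite{CP}; see also \cite{GS}. In those works uniform convexity of the target allows one to close the inequality by taking a supremum. Here we iterate it along a Markov chain, and each step costs a constant. The chain may need of order $\log d$ steps to mix. The main point of the paper is that $\log\log d$ steps are nevertheless enough to average the second differences of the potential, even when the increment is chosen adversarially from the starting point.

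\medskip
\noindent\textbf{Notation}:

$C,C_0,C_1$: positive universal constants; $C$ may change from line to line.

$\gamma=\gamma_d$; the same symbol denotes its density. $G$ is a vector with law $\gamma$, independent of everything introduced before it.

$\W_1,\W_2$: Wasserstein distances. $\HH(\cdot|\cdot)$: relative entropy.

$I(U;X)=\E\,\HH(\law(X|U)\,|\law X)$: mutual information.

$\|\cdot\|$, $\|\cdot\|_{S_p}$: operator and Schatten norms of a matrix.

$f_h(x)=f(x+h)-f(x)-h\cdot\nabla f(x)$, used for the potentials $f=a,b$.

Log-concave measures are assumed to have a density.

\section{Entropic potentials}\label{sec_pot}

\subsection{Known results}
We use the data processing inequality, the joint convexity of $\HH$ and Pinsker's inequality. We also use that $I(U;X)\le\E\,\HH(\law(X|U)|\mu)$ for every $\mu$, and that $I((U_1,U_2);X)\le I(U_1;X)+I(U_2;X)$ if $U_1,U_2$ are independent given $X$. We further need the following facts; see \cite{Vil} for (F1) and (F2).

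\begin{itemize}
\item[(F1)] $\W_2^2(\mu,\gamma)\le2\HH(\mu|\gamma)$. If $\rho$ is $\sigma$-concentrated, then $\W_1^2(\mu,\rho)\le2\sigma^2\HH(\mu|\rho)$.
\item[(F2)] If $\nu$ is log-concave, then $\HH(\cdot|\nu)$ is convex along $\W_2$-geodesics.
\item[(F3)] A probability density equal to $e^{-|y|^2/2\beta}$ times a log-concave function has covariance at most $\beta\,\Id$ \cite{BL}.
\item[(F4)] Let $\nu$ be log-concave, and suppose $\nu(\dist(\cdot,A)>t)\le C_0e^{-t^2/C_0}$ for all $t>0$ whenever $\nu(A)\ge1/2$. Then $\nu$ satisfies a logarithmic Sobolev inequality \cite{Mil}, and hence $\W_2^2(\cdot,\nu)\le C\,\HH(\cdot|\nu)$ \cite{OV}, with constants depending only on $C_0$.
\item[(F5)] For symmetric matrices $A_i$, independent random signs $\epsilon_i$ and $p\ge2$,
$(\E\|\sum\epsilon_iA_i\|_{S_p}^p)^{1/p}\le C\sqrt p\,(\sum\|A_i\|_{S_p}^2)^{1/2}$. This follows from the noncommutative Khintchine inequality \cite{Pis}.
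\item[(F6)] If $\nu$ is log-concave, some contraction pushes $\nu*\gamma$ to $\nu$ \cite[Theorem 1.2]{KP}.
\item[(F7)] If $f$ is $L$-Lipschitz, the probability measure proportional to $e^f\gamma_n$ is an $e^{10(L+L^2)}$-Lipschitz image of $\gamma_n$ \cite[Theorem 1]{FMS}.
\end{itemize}
Finally, by the Arzel\`a--Ascoli theorem, a weak limit of $L$-Lipschitz images of $\gamma_n$ is again one.

\subsection{The potentials and their Markov chain}
In Sections \ref{sec_pot}--\ref{sec_approx}, $\nu$ is centered, log-concave, supported in the ball of radius $D\ge100$ about the origin, and satisfies
\begin{equation}\label{T2}
\W_2^2(\rho,\nu)\le\HH(\rho|\nu)\quad\text{for all }\rho.
\end{equation}
We put $\ell=\log D\ge4$. From \eqref{T2} we get
\begin{equation}\label{mean}
\Big|\int y\,d\rho\Big|^2\le\HH(\rho|\nu),\qquad\Cov\nu\le\tfrac12\Id,
\end{equation}
the second inequality by applying the first to small exponential tilts of $\nu$.

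The entropic optimal coupling of $\gamma$ and $\nu$ for the cost $|x-y|^2/2$, at unit temperature, has the form
\[
\pi(dx,dy)=e^{x\cdot y-a(x)-b(y)}\gamma(dx)\nu(dy),
\]
see \cite{Nutz}. The potentials can be defined everywhere so that
\[
a(x)=\log\int e^{x\cdot y-b(y)}d\nu(y),\qquad b(y)=\log\int e^{x\cdot y-a(x)}d\gamma(x).
\]
Both are smooth and convex. The conditional laws of $\pi$ are
\[
P_x(dy)=e^{x\cdot y-a(x)-b(y)}\nu(dy),\qquad Q_y(dx)=e^{x\cdot y-a(x)-b(y)}\gamma(dx).
\]
Thus $\gamma P=\nu$, $\nu Q=\gamma$, and the Markov kernel $K=PQ$ preserves $\gamma$. The mean and covariance of $P_x$ are $\nabla a(x)$ and $\nabla^2a(x)$, and similarly for $Q_y$ and $b$. Using \eqref{mean} and (F3),
\begin{equation}\label{basic}
|\nabla a|\le D,\qquad\tr\nabla^2a\le D^2,\qquad\int\nabla^2a\,d\gamma\le\tfrac12\Id,\qquad\nabla^2b\le\Id.
\end{equation}
Let $Q_y^h$ be the translate of $Q_y$ by $h$. Integration by parts gives $\int(x+\nabla a)\,dQ_y=y$, and a direct calculation then yields
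\begin{align}
\HH(P_x|P_{x+h})&=a_h(x),\label{HP}\\
\HH(Q_y^h|Q_{y+k})&=b_k(y)-h\cdot k+\tfrac12|h|^2+\int a_h\,dQ_y.\label{HQ}
\end{align}

\begin{lemma}\label{lm_rec}
For every $h\in\R^d$ we have $a_h\le\frac12|h|^2+Ka_h$.
\end{lemma}

\begin{proof}
\textbf{1}. We first derive a known transport inequality, cf.\ \cite{CE}. Let $(Y_0,Y_1)$ be an optimal coupling of $P_x$ and $P_{x+h}$, and let $\mu_t$ be the law of $Y_t=(1-t)Y_0+tY_1$. The function $-\log(dP_x/d\nu)$ differs from $b$ by an affine function, so (F2) gives
\[
0\le\HH(\mu_t|P_x)\le t\,\HH(P_{x+h}|P_x)+\E\big[b(Y_t)-(1-t)b(Y_0)-tb(Y_1)\big].
\]
Dividing by $t$ and letting $t\to0$, we obtain $\HH(P_{x+h}|P_x)\ge\E\,b_{Y_1-Y_0}(Y_0)$.

\textbf{2}. Since \eqref{HQ} is nonnegative, step 1 implies
\[
\HH(P_{x+h}|P_x)\ge h\cdot(\nabla a(x+h)-\nabla a(x))-\tfrac12|h|^2-Ka_h(x).
\]
By \eqref{HP} the left side equals $h\cdot(\nabla a(x+h)-\nabla a(x))-a_h(x)$.
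\end{proof}

Entropy contraction of the following kind is familiar from the analysis of Sinkhorn's algorithm, see e.g.\ \cite{DM}.

\begin{lemma}\label{lm_contr}
For every probability measure $\mu$,
\[
\HH(\mu K|\gamma)\le\min\{2D^2,\tfrac12\HH(\mu|\gamma)\}.
\]
Moreover $\nabla^2a\le M\,\Id$ on $\R^d$, where $M=10\ell$.
\end{lemma}

\begin{proof}
By \eqref{HQ} and \eqref{basic}, $\HH(Q_y|Q_{y'})\le|y-y'|^2/2$. Joint convexity gives $\HH(\mu K|\gamma)\le\frac12\W_2^2(\mu P,\nu)$. This is at most $2D^2$, and also at most $\frac12\HH(\mu P|\nu)\le\frac12\HH(\mu|\gamma)$.

Letting $h\to0$ in Lemma \ref{lm_rec} and iterating, we get $\nabla^2a\le j\,\Id+K^j\nabla^2a$. Since $\HH(\delta_xK^j|\gamma)\le2^{2-j}D^2$, Pinsker's inequality and \eqref{basic} give $\|K^j\nabla^2a\|\le\frac12+2^{(1-j)/2}D^3$. Take $j=\lceil1+6\log_2D\rceil$.
\end{proof}

\section{Semiconcavity at typical points}\label{sec_typ}

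At typical points the bound $M$ of Lemma \ref{lm_contr} can be replaced by its logarithm.

\begin{theorem}\label{thm_typical}
There is $\Lambda$ with $1\le\Lambda\le C\log\ell$ such that the function
\[
\omega(x)=\sup_{h\in\R^d}\big\{a_h(x)-\Lambda|h|^2\big\}\ge0
\]
satisfies $\int\omega\,d\gamma\le C$.
\end{theorem}

The theorem rests on the next lemma. In its proof we repeatedly replace what is known about the increment by a few samples from a conditional law. Each replacement halves the information, up to an additive term, and hardly changes the conditional mean of the Hessian. The sampling is in the spirit of Maurey's empirical method. Conditioning on a small amount of information in order to control a matrix is in the spirit of Eldan's low-entropy decompositions \cite{El}.

\begin{lemma}\label{lm_key}
There is an integer $J\le C\log\ell$ with the following property. Let $X_0\sim\gamma$, and let $\xi$ be a function of $X_0$ taking finitely many values in $\R^d$, with $|\xi|\le2D$. Then
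\[
\E\,(K^Ja_\xi)(X_0)\le C_0(1+\E|\xi|^2).
\]
\end{lemma}

\begin{proof}
Put $R^2=1+\E|\xi|^2$ and $m=\lceil C_1\ell^5\rceil$, where $C_1$ is fixed in step 2. Let $J$ be the least integer such that
\[
\eta:=2^{1-J}\le\frac1{32mM^3}.
\]
Then $J\le C\log\ell$. Run the chain $X_0\to Y_1\to X_1\to\dots\to Y_J\to X_J$ with the kernels $P$ and $Q$ alternately. Write $X=X_J$, $Y=Y_J$ and $Z=X+t\xi$, where $t$ is uniform on $[0,1]$ and independent of the chain. Set
\[
\Gamma=\nabla a(X+\xi)-\nabla a(X),\qquad c=\E\,\xi\cdot\Gamma=\E\,a_\xi(X)+\E\,a_{-\xi}(X+\xi).
\]
Both terms on the right are nonnegative and finite, and the first is the quantity to be estimated. It suffices to show $c\le CR^2$.

\textbf{1}. Call $V$ an \emph{observation} if it is a function of $\xi$ and of auxiliary randomness independent of the chain and of $t$. Conditionally on $V$, the chain still evolves by $P$ and $Q$. Hence Lemma \ref{lm_contr} gives
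\begin{equation}\label{sdpi}
I(V;X)\le I(V;Y)\le I(V;X_{J-1})\le\eta\,I(V;X_0)=\eta\,I(V;\xi).
\end{equation}
Let $H(V)=\HH(\law(Z|V)|\gamma)$. By \eqref{HQ}, \eqref{basic} and Lemma \ref{lm_contr},
\[
\HH(Q_y^h|Q_{y+k})\le|k|^2+M|h|^2.
\]
Given $V$, couple $Y$ optimally with a vector $Y'$ of law $\nu$. Then $\law(Z|V)=\E[Q_Y^{t\xi}|V]$ and $\gamma=\E[Q_{Y'}|V]$. By \eqref{T2}, $\E|Y-Y'|^2\le I(V;Y)$. Joint convexity therefore yields
\begin{equation}\label{HV}
I(V;Z)\le\E H(V)\le\min\{4D^2,\eta I(V;\xi)\}+MR^2.
\end{equation}

\textbf{2}. Define observations recursively. Let $V_0=\xi$. Given $V_k$, let $V_{k+1}=(Z_1,\dots,Z_m)$ consist of $m$ independent samples from $\law(Z|V_k)$, drawn with fresh randomness. Then
\[
I(V_{k+1};\xi)\le I(V_{k+1};V_k)\le m\,I(V_k;Z)\le\min\{4mD^2,\tfrac12I(V_k;\xi)\}+mMR^2.
\]
Let $n=\lceil3+2\log_2D\rceil\le4\ell$ and, from now on, $V=V_n$. It follows that
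\begin{equation}\label{IV}
I(V;\xi)\le3mMR^2.
\end{equation}

Let $B_k=\E[\nabla^2a(Z)|V_k]$, so that $B_{k+1}=\E[B_k|V_{k+1}]$. The empirical mean $\widehat B_k=\frac1m\sum_i\nabla^2a(Z_i)$ is a function of $V_{k+1}$. Thus
\[
B_k-B_{k+1}=(B_k-\widehat B_k)-\E[B_k-\widehat B_k\,|\,V_{k+1}].
\]
We have $\|\nabla^2a\|_{S_\ell}\le(M^{\ell-1}D^2)^{1/\ell}\le e^2M$. Symmetrization and (F5), applied conditionally on $V_k$, give $(\E\|B_k-\widehat B_k\|^\ell)^{1/\ell}\le CM\sqrt{\ell/m}$. Summing over $k$ and taking $C_1$ large,
\[
(\E\|B_0-B_n\|^\ell)^{1/\ell}\le CnM\sqrt{\ell/m}\le1.
\]
Since $|\xi|\le2D$, H\"older's inequality gives
\begin{equation}\label{BB}
\E|(B_0-B_n)\xi|^2\le(2D)^{4/\ell}(\E|\xi|^2)^{1-2/\ell}\le CR^2.
\end{equation}

\textbf{3}. The matrix $B_n$ has few large eigenvalues. Let $\Pi=\Pi(V)$ be its spectral projection for the interval $(3,\infty)$, and let $\rho=\law(Z|V)P$. Recall that $\nabla^2a(z)=\Cov P_z$. Using \eqref{T2}, \eqref{mean} and $\HH(\rho|\nu)\le H(V)$,
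\[
3\rank\Pi\le\int|\Pi y|^2d\rho\le2\int|\Pi y|^2d\nu+2\W_2^2(\rho,\nu)\le\rank\Pi+2H(V).
\]
By \eqref{HV} and \eqref{IV}, $\E\rank\Pi\le2MR^2$.

Consequently $\Pi\xi$ can be approximately described with little further information. Let
\[
U=(V,\ \xi+M^{-1/2}G),\qquad\zeta=\Pi(\xi+M^{-1/2}G).
\]
Then $U$ is an observation, $\zeta$ is a function of $U$, and $\E|\zeta|^2\le3R^2$. Also $I(U;\xi)\le I(V;\xi)+\frac12MR^2\le4mMR^2$, so \eqref{sdpi} gives
\begin{equation}\label{IU}
I(U;X)\le\frac{R^2}{8M^2}.
\end{equation}
We have $\E[\Gamma|\xi,V]=B_0\xi$ and $\E\,\Pi\xi\cdot\Gamma=\E\,\zeta\cdot\Gamma$. Since $\|(\Id-\Pi)B_n\|\le3$, it follows from \eqref{BB} that
\begin{equation}\label{csplit}
c=\E\,\zeta\cdot\Gamma+\E\,(\Id-\Pi)\xi\cdot B_0\xi\le2R\,\big\|\E[\Gamma|U]\big\|_{L^2}+CR^2.
\end{equation}

\textbf{4}. We estimate the two terms of $\E[\Gamma|U]$. The vector $\E[\nabla a(X)|U]$ is the mean of the measure $\E[P_X|U]$. By \eqref{mean} and data processing, its squared $L^2$ norm is at most $I(U;X)\le R^2$.

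For the other term, given $U$, couple $X$ optimally with a vector $X+\theta$ of law $\gamma$. By (F1) and \eqref{IU}, $\E|\theta|^2\le R^2/(4M^2)$. Since $\E[P_{X+\theta}|U]=\nu$, \eqref{mean} and joint convexity give
\[
\big\|\E[\nabla a(X+\xi)|U]\big\|_{L^2}^2\le\E\,\HH(P_{X+\xi}|P_{X+\theta})
=\E\big[a_{-\xi}(X+\xi)+a_\theta(X)-\theta\cdot\Gamma\big].
\]
Here $a_\theta\le M|\theta|^2/2$ and $|\Gamma|\le M|\xi|$, so the right side is at most $c+R^2$. Now \eqref{csplit} becomes
\[
c\le2R\sqrt{c+R^2}+CR^2,
\]
which implies $c\le CR^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_typical}]
We may assume $C_0\ge1$. Let $\Lambda=J/2+C_0$. Iterating Lemma \ref{lm_rec} gives $a_h\le\frac J2|h|^2+K^Ja_h$. So for every $\xi$ as in Lemma \ref{lm_key},
\[
\E\big[a_\xi(X_0)-\Lambda|\xi|^2\big]\le C_0.
\]
Since $a_h\le2D|h|$, the supremum defining $\omega$ may be restricted to the ball $|h|\le2D$. Let $\xi$ maximize $a_h(X_0)-\Lambda|h|^2$ over a finite subset of this ball containing $0$. As the subset increases to a dense one, monotone convergence gives $\int\omega\,d\gamma\le C_0$.
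\end{proof}

\section{Lipschitz transport: the approximate case}\label{sec_approx}

\begin{theorem}\label{thm_approx}
Under the assumptions of Section \ref{sec_pot}, there is a map $F:\R^{2d}\to\R^d$ such that
\[
\Lip(F)\le C\log\ell,\qquad\W_1(F_\#\gamma_{2d},\nu)\le C\log\ell.
\]
\end{theorem}

\begin{proof}
\textbf{1}. With $\Lambda$ and $\omega$ from Theorem \ref{thm_typical}, define
\[
\tilde a(x)=\inf_{z}\big\{a(z)+\nabla a(z)\cdot(x-z)+\Lambda|x-z|^2+\omega(z)\big\}.
\]
Then $a\le\tilde a\le a+\omega$, and $\tilde a-\Lambda|x|^2$ is concave. Let
\[
\tilde b(y)=\log\int e^{x\cdot y-\tilde a(x)}d\gamma(x)\le b(y),\qquad\beta=2\Lambda+1.
\]
The function $u=\tilde a+|x|^2/2$ satisfies $u(x+h)+u(x-h)\le2u(x)+\beta|h|^2$. Substitute $x\pm h$ for $x$ in the integral defining $\tilde b(y\pm k)$ and apply the Cauchy--Schwarz inequality. This gives
\[
\tilde b(y+k)+\tilde b(y-k)-2\tilde b(y)\ge2h\cdot k-\beta|h|^2.
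\]
The choice $h=k/\beta$ shows that $\tilde b-|y|^2/2\beta$ is convex.

\textbf{2}. Define probability measures
\[
\mu_x(dy)=e^{x\cdot y-\hat a(x)-\tilde b(y)}\nu(dy),\qquad\tilde\pi(dx,dy)=\gamma(dx)\mu_x(dy),
\]
where $\hat a(x)$ is the normalizing constant, and let $\rho$ be the second marginal of $\tilde\pi$. By Lemma \ref{lm_tilt}, $\rho=F_\#\gamma_{2d}$ with $\Lip(F)\le2\beta$.

Fubini's theorem gives $\int e^{\hat a-\tilde a}d\gamma=1$, so $\int\hat a\,d\gamma\le\int\tilde a\,d\gamma$ by Jensen's inequality. Therefore
\[
\HH(\nu|\rho)\le\HH(\pi|\tilde\pi)=\int(\hat a-a)\,d\gamma+\int(\tilde b-b)\,d\nu\le\int\omega\,d\gamma\le C.
\]
As $\rho$ is $2\beta$-concentrated, (F1) gives $\W_1(\nu,\rho)\le C\beta$.
\end{proof}

The coupling $\tilde\pi$ has the Brenier--Strassen form studied in \cite{GJ,KR}. It consists of the $\beta$-Lipschitz gradient map $\nabla\hat a$ followed by a martingale step. The additional feature is that the martingale step has uniformly log-concave laws, so it can itself be realized by a Lipschitz map.

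\section{Lipschitz transport: the exact case}

\subsection{Removing the error}
The next result involves no dependence on the dimension.

\begin{theorem}\label{thm_exact}
Let $\nu$ be a log-concave, $L$-concentrated probability measure on $\R^d$. Suppose $F:\R^n\to\R^d$ is $L$-Lipschitz and $\W_1(F_\#\gamma_n,\nu)\le L$. Then $\nu$ is a $CL$-Lipschitz image of $\gamma_{n+d}$.
\end{theorem}

\begin{proof}
Let $k\ge2$ be a large universal constant, fixed in step 3. By scaling we may assume $L=\varepsilon\le1$, where $\varepsilon$ is small and depends only on $k$. Put $\rho=F_\#\gamma_n$.

\textbf{1}. We construct a coupling $(Y,Y+Z)$ of $\nu$ and $\rho$ with
\begin{equation}\label{coupl}
\E\,\chi(|Z|)\le4,\qquad\text{where }\chi(t)=e^{t^2/(C_1\varepsilon^2)}.
\end{equation}
Both measures are $\varepsilon$-concentrated. If a set $A$ has measure at least $1/2$ for one of them, then $\dist(\cdot,A)$ has mean at most $2\varepsilon$ for that measure, hence at most $3\varepsilon$ for both. For $C_1$ large, $\chi(\dist(\cdot,A))$ then has mean at most $2$ for both.

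Let $f,g$ be bounded and continuous with $f(y)-g(y')\le\chi(|y-y'|)$. Let $m_f$ be a median of $f$ under $\nu$, and $m_g$ a median of $g$ under $\rho$. Taking $A=\{g\le m_g\}$ and $A=\{f\ge m_f\}$, we get $\int(f-m_g)_+d\nu\le2$ and $\int(m_f-g)_+d\rho\le2$. In the formula
\[
\int f\,d\nu-\int g\,d\rho=\int_\R\big[\nu(f>s)-\rho(g>s)\big]\,ds,
\]
the ranges $s\ge m_g$ and $s<\min\{m_f,m_g\}$ thus contribute at most $2$ each. For $m_f\le s<m_g$ the integrand is nonpositive. Kantorovich duality now gives \eqref{coupl}.

\textbf{2}. Let $p$ and $p'$ be the densities of $\nu*\gamma$ and $\rho*\gamma$, and let $V=\log(p/p')$. We bound $V$ pointwise by a Harnack type argument. For $w\in\R^d$, let $\E_w$ be the expectation for the law of $(Y,Z)$ reweighted by $\gamma(w-Y)/p(w)$. Then
\[
e^{-V(w+h)}=\E_{w+h}\exp\big(Z\cdot(w+h-Y)-\tfrac12|Z|^2\big).
\]
The exponent is at most $|h|^2/k+\Xi_w$ in absolute value, where $\Xi_w=|Z\cdot(w-Y)|+k|Z|^2$. Using Jensen's inequality for the upper bound on $V$,
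\[
|V(w+h)|\le|h|^2/k+\log\E_{w+h}e^{\Xi_w}.
\]
The density of $\E_{w+h}$ with respect to $\E_w$ is $e^{h\cdot Y-\lambda(h)}$, where $\lambda(h)=\log\E_we^{h\cdot Y}$. By (F3), $\nabla^2\lambda\le\Id$. H\"older's inequality with exponents $k$ and $k'=k/(k-1)$ gives
\[
\log\E_{w+h}e^{\Xi_w}\le\frac1k\log\E_we^{k\Xi_w}+\frac{\lambda(k'h)}{k'}-\lambda(h)\le\frac1k\log\E_we^{k\Xi_w}+\frac{|h|^2}{2(k-1)}.
\]
If $\varepsilon$ is small, \eqref{coupl} implies
\[
\int\E_we^{k\Xi_w}\,p(w)\,dw=\E\,e^{k|Z\cdot G|+k^2|Z|^2}\le2\,\E\,e^{3k^2|Z|^2/2}\le8.
\]
So $A=\{w:\E_we^{k\Xi_w}\le16\}$ has $(\nu*\gamma)$-measure at least $1/2$. With $r=1+\dist(\cdot,A)$, the preceding estimates give $|V|\le3r^2/k$.

Next, $p$ is log-concave and $\nabla^2\log p'\ge-\Id$, so $\nabla^2V\le\Id$. Apply the inequality $V(w+h)\le V(w)+h\cdot\nabla V(w)+|h|^2/2$ with $h$ of length $r(w)/\sqrt k$, opposite to $\nabla V(w)$. Since $r(w+h)\le2r(w)$, we conclude that
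\[
|V|\le3r^2/k,\qquad|\nabla V|\le16r/\sqrt k.
\]

\textbf{3}. The map $\widetilde F(x,z)=F(x)+z$ is $2$-Lipschitz and pushes $\gamma_{n+d}$ to $\rho*\gamma$. With $v=V\circ\widetilde F$, it pushes the probability measure $e^v\gamma_{n+d}$ to $\nu*\gamma$. The function $R=1+\frac12\dist(\widetilde F,A)$ is $1$-Lipschitz, and
\[
|v|\le12R^2/k,\qquad|\nabla v|\le64R/\sqrt k\quad\text{a.e.}
\]
The measure $\nu*\gamma$ is $\sqrt2$-concentrated and $\W_1(\rho*\gamma,\nu*\gamma)\le1$, so $\int R\,d\gamma_{n+d}\le3$. For $k$ large, Lemma \ref{lm_pert} shows that $e^v\gamma_{n+d}$ is a $C$-Lipschitz image of $\gamma_{n+d}$. Composing with $\widetilde F$ and with the contraction in (F6) completes the proof.
\end{proof}

\subsection{The contraction theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
By scaling let $\sigma=1$. Then $\Cov\nu\le\Id$, so $d_{\mathrm{eff}}\le d$. Let $\nu'$ be $\nu$ conditioned on the ball $|y|\le2\sqrt{d_{\mathrm{eff}}}$, which has measure at least $3/4$. By (F1), $\W_1(\nu',\nu)\le1$.

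The measure $\nu'$ is log-concave and $\nu'\le2\nu$. Hence it satisfies the hypothesis of (F4) with a universal constant. After centering $\nu'$ and shrinking it by a universal factor, we are in the setting of Section \ref{sec_pot} with $D=100+4\sqrt{d_{\mathrm{eff}}}$. Apply Theorem \ref{thm_approx} and undo the normalization. We obtain $F:\R^{2d}\to\R^d$ such that $\Lip(F)$ and $\W_1(F_\#\gamma_{2d},\nu)$ are at most $C\log\log(30+d_{\mathrm{eff}})$. Theorem \ref{thm_exact} with $n=2d$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{1}. The first inequality in (1) is well known, cf.\ \cite{Har}. Let $\nu=F_\#\gamma_n$ with $\Lip(F)\le L$. By the Clark--Ocone formula, $F(B_1)=\int_0^1A_t\,dB_t$ for a Brownian motion $B$, with $\|A_t\|\le L$. For an independent Brownian motion $B'$, the vector $\int_0^1(L^2\Id-A_tA_t^T)^{1/2}dB'_t$ has mean zero given $B$, and its sum with $F(B_1)$ has law $N(0,L^2\Id)$. Hence $\sigma_{\cx}(\nu)\le L$.

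\textbf{2}. If $\nu\le_{\cx}N(0,s^2\Id)$, then $\int e^{h\cdot y}d\nu\le e^{s^2|h|^2/2}$ for all $h$. By the main theorem of \cite{OAI}, a centered log-concave measure with such subgaussian marginals satisfies $\operatorname{Ent}_\nu(f^2)\le Cs^2\int|\nabla f|^2d\nu$ for all smooth compactly supported $f$. Herbst's argument shows that $\nu$ is $Cs$-concentrated, and Theorem \ref{thm1} gives the rest of (1).

\textbf{3}. A body as in (2) lies in the ball of radius $d+1$ \cite{KLS}. An isotropic log-concave measure whose support has diameter $\Delta$ satisfies $\operatorname{Ent}_\nu(f^2)\le C\Delta\int|\nabla f|^2d\nu$ \cite{LV}. Thus Theorem \ref{thm1} applies with $\sigma=C\sqrt d$ and $d_{\mathrm{eff}}\le1$.

For the isotropic simplex with $d\ge2$, consider its homothetic copy of ratio $1/2$ at a vertex. It has measure $2^{-d}$, and the coordinate in the direction of that vertex is at least $d/4$ on it. So the simplex is $\sigma$-concentrated only if $\sigma\ge\sqrt d/C$.
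\end{proof}

\section{Optimal mappings versus Lipschitz mappings}

\begin{proof}[Proof of Theorem \ref{thm3}]
\textbf{1}. If $Y\sim\nu$, then $\|Y\|_\infty$ has the law of $|G|$, and $Y/\|Y\|_\infty$ is independent of it and uniform on the boundary of the square. Map the unit circle onto this boundary at constant speed and extend homogeneously. The resulting map is Lipschitz and pushes $\gamma_2$ to $\nu$.

\textbf{2}. Suppose that the Brenier map $\nabla\varphi$ is $L$-Lipschitz, with $\varphi(0)=0$. By uniqueness $\varphi$ is even in each coordinate. Along a sequence $r\to\infty$, the functions $\varphi_r(x)=\varphi(rx)/r^2$ converge in $C^1_{\mathrm{loc}}$ to a convex function $\varphi_\infty$. The map $\nabla\varphi_r$ pushes $\mu_r\propto e^{-r^2|x|^2/2}$ to $\nu_r\propto e^{-r^2\|y\|_\infty^2/2}$.

For large $r$, $\nabla\varphi_r$ maps $B(x,\epsilon)$ into $B(\nabla\varphi_\infty(x),(L+1)\epsilon)$. Comparing the exponential rates of the masses of these balls and letting $\epsilon\to0$, we get $\|\nabla\varphi_\infty(x)\|_\infty\le|x|$. On the other hand, for every $y$ and large $r$,
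\[
\nu_r(B(y,\epsilon))>\mu_r(|x|>\|y\|_\infty+\epsilon).
\]
So some $x$ with $|x|\le\|y\|_\infty+\epsilon$ is mapped into $B(y,\epsilon)$. Passing to the limit, $y=\nabla\varphi_\infty(x)$ for some $x$ with $|x|\le\|y\|_\infty$. Thus the Legendre transform $\psi=\varphi_\infty^*$ is finite and
\begin{equation}\label{eik}
\min\{|x|:\ x\in\partial\psi(y)\}=\|y\|_\infty\quad\text{for all }y.
\end{equation}
Also $\psi-|y|^2/2L$ is convex and even in each coordinate.

\textbf{3}. Let $t>1$. If $(x_1,x_2)\in\partial\psi(t,0)$, then by symmetry $(x_1,0)\in\partial\psi(t,0)$ and $x_1\ge0$. So $x_1\ge t$ by \eqref{eik}, and $\psi(t,0)\ge\psi(1,0)+(t^2-1)/2$.

Choose $s\in(0,1)$ such that $\psi$ is differentiable at $(t,s)$ for a.e.\ $t>1$. At these points $|\nabla\psi|=t$ and $\partial_2\psi\ge s/L$, whence $\partial_1\psi\le t-s^2/(2L^2t)$. Integrating,
\[
0\le\psi(t,s)-\psi(t,0)\le\psi(1,s)-\psi(1,0)-\frac{s^2}{2L^2}\log t.
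\]
This is impossible for large $t$. The assertion about projections follows by scaling and the Gozlan--Juillet criterion recalled in the introduction; see \cite{GJ} or \cite[Section 7]{KR}.
\end{proof}

\appendix

\section{Lipschitz parametrization of exponential tilts}

The following is a version with a parameter of the heat flow construction of \cite{KM}.

\begin{lemma}\label{lm_tilt}
Let $\beta\ge3$, and let $\mu$ be a compactly supported probability measure whose density is $e^{-|y|^2/2\beta}$ times a log-concave function. Let $\mu_x$ be the probability measure proportional to $e^{x\cdot y}\mu(dy)$. Then $\int\mu_x\,d\gamma(x)$ is a $2\beta$-Lipschitz image of $\gamma_{2d}$.
\end{lemma}

\begin{proof}
The measures $\mu_x*N(0,s\,\Id)$, $s>0$, are transported by the velocity field
\[
v_s(x,y)=\frac{y-m_s(x+y/s)}{2s},
\]
where $m_s(h)$ is the mean of the probability measure proportional to $e^{h\cdot w-|w|^2/2s}\mu(dw)$. By (F3), $0\le Dm_s\le\frac{\beta s}{\beta+s}\Id$. So $v_s$ is globally Lipschitz, and
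\[
D_yv_s\ge\frac{\Id}{2(\beta+s)},\qquad\|D_xv_s\|\le\frac{\beta}{2(\beta+s)}.
\]
Let $\delta(s)$ be the distance between two trajectories with parameters $x$ and $x'$. These bounds show that $(\delta(s)-\beta|x-x'|)/\sqrt{\beta+s}$ is nondecreasing. Hence, for $S>1$,
\begin{equation}\label{traj}
\delta(1/S)\le\beta|x-x'|+\sqrt{(\beta+1)/S}\;\delta(S).
\end{equation}
Let $F_S(x,z)$ be the position at time $1/S$ of the trajectory with parameter $x$ which is at $\sqrt Sz$ at time $S$. By \eqref{traj}, $F_S$ is $2\beta$-Lipschitz.

Suppose $\mu$ is supported in the ball of radius $D$. Then $N(0,S\,\Id)$ and $\mu_x*N(0,S\,\Id)$ can be coupled within distance $D$. By \eqref{traj}, the law of $F_S(x,G)$ is within $\W_1$-distance $D\sqrt{(\beta+1)/S}$ of $\mu_x*N(0,S^{-1}\Id)$. Let $S\to\infty$ and use the weak closedness of the class of $2\beta$-Lipschitz images.
\end{proof}

\section{Perturbations of the Gaussian with small quadratic growth}

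The perturbation in the next lemma has unbounded gradient, and no bound on its Hessian is assumed. We reduce it to a Lipschitz perturbation by rearranging mass along the trajectories of one vector field, which plays the role of the radial direction.

\begin{lemma}\label{lm_pert}
There is a universal $\delta_0>0$ with the following property. Let $R:\R^n\to[1,\infty)$ be $1$-Lipschitz with $\int R\,d\gamma_n\le3$. Let $v$ be locally Lipschitz with $|v|\le\delta_0R^2$ and $|\nabla v|\le\delta_0R$ a.e. Then the probability measure proportional to $e^v\gamma_n$ is a $C$-Lipschitz image of $\gamma_n$.
\end{lemma}

\begin{proof}
By mollification and weak closedness we may assume that $v$ is smooth and satisfies the bounds with $\delta=4\delta_0$. Below, $A$ is a large universal constant and $\delta$ is small.

\textbf{1}. We regularize $R^2$ in the manner of Lasry and Lions \cite{LL}:
\[
u(z)=\inf_y\{R(y)^2+|z-y|^2\},\qquad q_0(x)=\sup_z\{u(z)-2|x-z|^2\}.
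\]
Then $R^2/2\le q_0\le2R^2$, and $q_0+2|x|^2$ is convex. The function
\[
q_0(x)-2|x|^2=\sup_z\{u(z)-|z|^2-|2x-z|^2\}
\]
is concave, since the expression in braces is jointly concave. So $\nabla q_0$ is $4$-Lipschitz.

Let $O_t$ be the Ornstein--Uhlenbeck semigroup and $\mathcal G=\int_0^\infty e^{-t}O_t\,dt$. As in Rubio de Francia's iteration, set
\[
q=A+2\sum_{j\ge0}2^{-j}\mathcal G^jq_0,\qquad\bar q=\int q\,d\gamma_n.
\]
Then $q\ge A+R^2$, $\mathcal Gq\le2q$, and $\bar q\le A+80$ because $\int R^2d\gamma_n\le10$. Also $\nabla q$ is $16$-Lipschitz, which together with $q\ge0$ gives $|\nabla q|\le6\sqrt q$. The $C^1$ vector field $w=\mathcal G\nabla q=\int_0^\infty\nabla O_tq\,dt$ therefore satisfies
\[
\|Dw\|\le8,\qquad|w|\le9\sqrt q,\qquad x\cdot w-\operatorname{div}w=q-\bar q.
\]
Let $\Phi_t$ be its flow and $S(t,x)=\int_0^tq(\Phi_sx)\,ds$. Since $|w\cdot\nabla q|\le54q$,
\begin{equation}\label{flow}
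\|D\Phi_t\|\le e^{8|t|},\qquad e^{-54|t|}\le\frac{q(\Phi_tx)}{q(x)}\le e^{54|t|}.
\end{equation}
By Liouville's formula,
\begin{equation}\label{liou}
\gamma_n(\Phi_tx)\det D\Phi_t(x)=\gamma_n(x)\,e^{\bar qt-S(t,x)}.
\end{equation}

\textbf{2}. Define $g$ by
\[
e^{g(x)}=\int_0^\infty e^{v(\Phi_tx)-S(t,x)}dt.
\]
The function $\tilde v=v-\log q$ satisfies $|w\cdot\nabla\tilde v|\le9\delta q+54\le q/2$. Hence $|\tilde v(\Phi_tx)-\tilde v(x)|\le|S(t,x)|/2$. Taking $S$ as the variable of integration, we obtain
\begin{equation}\label{gv}
\tfrac23\le e^{g-\tilde v}\le2.
\end{equation}
For $t\ge0$ we have $S\ge At$, and \eqref{flow} gives
\[
\big|\nabla_x[v(\Phi_tx)-S(t,x)]\big|\le e^{35t}\sqrt{q(x)}\le e^{S/4}\sqrt{q(x)}.
\]
For $A$ large we may differentiate under the integral sign. We find $|\nabla e^g|\le4\sqrt q\,e^{\tilde v}$, so $g\in C^1$ and $|\nabla g|\le6\sqrt q$.

\textbf{3}. Let $N(t,x)=S(t,x)-g(\Phi_tx)$. Then $e^{-N(t,x)}=\int_t^\infty e^{v(\Phi_sx)-S(s,x)}ds$, so by \eqref{gv},
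\begin{equation}\label{dN}
\partial_tN(t,x)=e^{(v-g)(\Phi_tx)}\ge\tfrac12q(\Phi_tx).
\end{equation}
Thus $N(\cdot,x)$ has a unique zero $\tau(x)$, and $\tau\in C^1$. Since $N(0,x)=-g(x)$, \eqref{flow}, \eqref{dN} and \eqref{gv} give
\[
\frac{1-e^{-54|\tau|}}{54}\,q\le|S(\tau,\cdot)|\le2|g|\le2(\delta q+\log q+1)\le\frac q{200}.
\]
Hence $e^{54|\tau|}\le2$. At $t=\tau(x)$ we then have $|\nabla_xN|\le C\sqrt{q(x)}$ and $\partial_tN\ge q(x)/4$. Consequently
\begin{equation}\label{dtau}
|\nabla\tau|\le C/\sqrt q.
\end{equation}
Put $\Psi(x)=\Phi_{\tau(x)}(x)$. Its derivative is $D\Psi=D\Phi_\tau\,(\Id+w\otimes\nabla\tau)$, so $\Lip(\Psi)\le C$.

\textbf{4}. The equation $\Psi(x)=y$ means that $x=\Phi_{-t}y$ with $\int_{-t}^0q(\Phi_sy)\,ds=g(y)$. There is exactly one such $t$, so $\Psi$ is a bijection. From $N(t-s,\Phi_sx)=N(t,x)-S(s,x)$ we get $N(s+\tau(\Phi_sx),x)=S(s,x)$. Differentiate at $s=0$, and use \eqref{dN} and $g(\Psi)=S(\tau,\cdot)$. This gives
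\[
1+w\cdot\nabla\tau=q\,e^{S(\tau,\cdot)-v(\Psi)}>0.
\]
Together with \eqref{liou},
\[
e^{v(\Psi)}\gamma_n(\Psi)\det D\Psi=q\,e^{\bar q\tau}\gamma_n.
\]
So the diffeomorphism $\Psi$ pushes $q\,e^{\bar q\tau}\gamma_n$ to $e^v\gamma_n$. By step 1 and \eqref{dtau}, the function $\log q+\bar q\tau$ is $C$-Lipschitz. The lemma now follows from (F7).
\end{proof}

\end{document}
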